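\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\QQ}{\mathfrak{Q}}
\newcommand{\ty}{\mathfrak{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Jhat}{\widehat{J}}
\newcommand{\E}{\operatorname{\bf E}}
\newcommand{\Prob}{\operatorname{\bf P}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\defi}[1]{\textsf{#1}}
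\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Almost all odd degree hyperelliptic curves]{Almost all odd degree hyperelliptic curves,\\ ordered by Weil height, have only one rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G30; Secondary 11G10, 11N45, 11R45, 14G05}
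\keywords{hyperelliptic curve, rational point, Chabauty's method, Selmer group, higher descent}

\begin{abstract}
Fix $g \ge 2$, and order the polynomials $f \in \Q[x]$ of degree $2g+1$ by the Weil height of their coefficient vectors.
We prove that for a set of $f$ of density~$1$, the curve $y^2=f(x)$ has no rational point besides the one at infinity.
For $g \ge 3$ we prove the same for monic $f \in \Q[x]$, and we also rule out all unexpected points of degree at most $g-2$.
For a density~$1$ set of curves, the list of rational points can be certified by a finite computation.
The main step is to show that the $2$-adic logarithms of Selmer elements avoid any prescribed small set of directions.
We do this by lifting the first descent over a multiquadratic field to a matrix over a $2$-adic group ring.
This gives a version of Smith's method that works for twists far smaller than the height of the curve being twisted.
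\end{abstract}

\maketitle

\section{Introduction}

Poonen and Stoll \cite{PS} considered the curves $C \colon y^2=f(x)$ with $f \in \Z[x]$ monic of degree $2g+1$.
They showed that those with $C(\Q)=\{\infty\}$ have positive lower density if $g \ge 3$, and lower density at least $1-(12g+20)2^{-g}$.
One expects much more.
In any algebraic family of curves of a fixed genus $g \ge 2$, the members with a rational point that is not present generically should have density~$0$ \cite[Remark~10.11]{PS}.
We prove this for the family of all odd degree hyperelliptic curves over $\Q$, with $f$ running through $\Q[x]$ in order of height.

Call a closed point of $C$ \defi{unexpected} if it is neither $\infty$ nor the pullback of a closed point of the $x$-line.
Every rational point other than $\infty$ is unexpected.
Our results, all unconditional, are the following.
\begin{itemize}
\item Let $g \ge 2$. When the $f \in \Q[x]$ of degree $2g+1$ are ordered by Weil height, those with $C(\Q)=\{\infty\}$ have density~$1$ (Theorem~\ref{T:Weil}).
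\item For $g \ge 3$, the same holds for monic $f \in \Q[x]$, ordered by the extension to $\Q[x]$ of the height used in \cite{PS} (Theorem~\ref{T:monic}).
\item In both families, a density~$1$ set of curves has no unexpected point of degree at most $g-2$.
\item There is a procedure that proves $C(\Q)=\{\infty\}$ whenever it halts, and it halts on a set of density~$1$ (Theorem~\ref{T:effective}).
\end{itemize}

Clearing denominators turns $y^2=f(x)$ into an equation $dy^2=F(x)$ with $F \in \Z[x]$, in which $d$ and the height of $F$ have the same order of magnitude.
Our results come from a statement about such pairs (Theorem~\ref{T:main}).
There $F$ has height up to $X$, and $|d|$ need only range up to $\exp((\log X)^{9/10})=X^{o(1)}$.

\begin{remark}
Some averaging over $d$ is essential to our proof.
We do \emph{not} obtain density~$1$ for the ordering of \cite{PS}, in which only integral polynomials are counted.
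That problem remains open.
The two orderings list the same isomorphism classes of curves, but they weight them differently.
\end{remark}

The argument of \cite{PS} has been adapted to genus~$2$ by Romano and Thorne \cite{RT}, who obtained a positive proportion, and to quadratic points by Laga and Swaminathan \cite{LS}, who obtained a positive proportion for $g \ge 4$.
Gunther and Morrow \cite{GM} bounded the number of unexpected points of low degree for a positive proportion of curves.
None of these arguments can give density~$1$ in a fixed genus, for the following reason.
Let $J$ be the Jacobian of $C$, and let $\log \colon J(\Q_2) \twoheadrightarrow \Z_2^g$ be its logarithm.
Following McCallum \cite{McC}, one compares two subsets of $\PP^{g-1}(\Q_2)$: the directions of $\log C(\Q_2)$, and the directions of $\log J(\Q)$.
The theorem of Bhargava and Gross \cite{BG} describes the second set modulo~$2$.
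Since $\PP^{g-1}(\F_2)$ is finite, the two reductions meet with positive probability.
To do better, one needs the directions modulo arbitrarily high powers of~$2$, and no orbit parametrization is known that provides them.

Smith \cite{Smith1,Smith2} showed how to handle $2^k$-Selmer groups for all $k$ among the quadratic twists of one \emph{fixed} curve.
For $f$ with Galois group $S_{2g+1}$, he deduced that almost all twists in suitable congruence classes have at most three rational points \cite[Theorem~3.8]{Smith2}.
Barcau and Turcas \cite{BT} recently proved that almost all twists of any fixed hyperelliptic curve have only Weierstrass points as rational points.
Their proof uses character sums and Faltings' theorem, and is ineffective.
These are the results closest to ours.
In both, $f$ is fixed while $d \to \infty$.
In our setting $d$ is smaller than the discriminant of $f$, and the field $\Q(J[2])$ changes from curve to curve.

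Here is an outline of our proof.
For almost all $f$, a theorem of Lemke Oliver and Smith \cite{LOS} supplies a strong Chebotarev theorem in all the fields that we need.
The results of \cite{BG} and of Ho, Shankar and Varma \cite{HSV} bound the $2$-torsion in the class group of $\Q[x]/(f)$.
The first descent on $dy^2=f(x)$ is then governed by a matrix over $\F_2$, indexed mostly by the prime factors of $d$, whose off-diagonal blocks are equidistributed.
Over a multiquadratic field with Galois group $G$, the same construction gives a matrix over $\F_2[G]$.
A short argument (Lemma~\ref{L:lifting}) lifts it to a matrix over $\Z_2[G]$ whose specializations compute the logarithms of Selmer elements for $\#G$ twists at once.
We know nothing about the lift except its reduction.
But an alternating sum of its specializations over a $j$-dimensional cube of twists is divisible by $2^j$, and the quotient modulo~$2$ depends only on that reduction.
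The Cauchy--Schwarz inequality then shows that enough of the higher digits of the specializations are equidistributed.
The outcome is Theorem~\ref{T:directions}: the Selmer group meets a given set of directions with probability at most a constant times the measure of that set.

For $g \ge 3$, the directions coming from $C(\Q_2)$ have measure~$0$, and this finishes the proof.
For $g=2$ they have positive measure.
In that case we first use the primes dividing the leading coefficient of $f$ to show that a rational point must be divisible in $J(\Q)$ by a large power of~$2$.

Several ingredients are taken from Smith's work: summing over cubes of twists, detecting the sum by a symbol attached to two primes, and using a bilinear estimate to separate that symbol from the data attached to single primes.
The treatment of the first descent by character sums goes back to Heath-Brown \cite{HB}.
We use these ideas, but not the theorems of \cite{Smith1,Smith2}.

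\section{Notation}
\label{S:notation}

Fix $g \ge 2$, and let $n=2g+1$.
Write $f=f_0x^n+f_1x^{n-1}+\cdots+f_n$, and let $\Delta$ be its discriminant.
We consider only $f$ with $f_0\Delta \ne 0$.
Define
\[
 \calG_X=\{f \in \Z[x] : |f_i| \le X \text{ for all } i\}, \qquad
 \calF_X=\{f \in \Z[x] : f_0=1,\ |f_i| \le X^i \text{ for all } i\},
\]
and let $\calB_X$ be either of these.
``Almost all'' means all but a proportion $o(1)$ as $X \to \infty$.
For $d \ne 0$, let $C=C_{f,d}$ be the smooth projective model of $dy^2=f(x)$, and let $J=J_{f,d}$ be its Jacobian.
We map $\Sym^e C$ to $J$ by subtracting $e\infty$.

The integer $d$ will range over $0<|d| \le D$, where
\begin{equation}
\label{E:range}
 \exp\bigl((\log X)^{9/10}\bigr) \le D \le X.
\end{equation}
Put $\lambda=\log\log X$ and $X_0=\exp(\lambda^{12})$.
An integer $m \ge 1$ is fixed through the end of Section~\ref{S:higher}, and implied constants may depend on $g$ and $m$.
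A quantity is \defi{negligible} if it is $O(\exp(-c\lambda^6))$ for some constant $c>0$.
Fixed roots of negligible quantities are negligible, and so are sums of $\exp(O(\lambda^4))$ uniformly negligible quantities.
We write $\Prob$ for probability, $\E$ for expectation, and $\ee(t)$ for $e^{2\pi i t}$.

Let $L=\Q[x]/(f)$, and let $N$ be the splitting field of $f$.
The module $M=J[2]$ is independent of $d$.
It is the space of vectors of even weight in $\F_2^n$, and the Weil pairing is the dot product.
As an $S_n$-module, $M$ is faithful and absolutely irreducible.
Since $\F_2^n=M \oplus \F_2$, Shapiro's lemma gives $\HH^1(S_n,M)=0$.
For $\sigma \in S_n$, the invariants $M^\sigma$ and the coinvariants $M_\sigma$ are dual to each other.
Their dimension is one less than the number of cycles of $\sigma$.

For a field $k \supseteq \Q$, the group $\HH^1(k,M)$ is the kernel of the norm from $(L \otimes k)^\times/(L \otimes k)^{\times 2}$ to $k^\times/k^{\times 2}$ \cite{Schaefer}.
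If $k$ is local, the Tate pairing $\langle\ ,\ \rangle$ on this group is given by Hilbert symbols.
It is perfect, and it is alternating because $(c,c)=(c,-1)$ and $c$ has square norm.
The \defi{Kummer image}, that is, the image of $J(k)/2J(k)$, is its own annihilator.
We use Poitou--Tate duality in the following form \cite[I.4]{Milne}.
Let $S$ be a finite set of places of a number field, containing the archimedean places, the places above~$2$, and the places where $M$ is ramified.
Then the image of the classes unramified outside $S$ in the sum of the local groups $\HH^1$ at $S$ is its own annihilator.

Let $\calS(J)=\varprojlim \Sel_{2^k} J$ and $\Jhat(\Q_p)=\varprojlim J(\Q_p)/2^kJ(\Q_p)$.
There are maps $J(\Q) \to \calS(J) \to \Jhat(\Q_p)$.
If $J(\Q)[2]=0$, then $\calS(J)$ is the Tate module of $\Sel_{2^\infty} J$.
It is then a free $\Z_2$-module of finite rank, and $\calS(J)/2\calS(J)$ injects into $\Sel_2 J$.
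The same holds over any number field.

For each class of $d$ in $\Q_2^\times/\Q_2^{\times 2}$, choose a $\Z_2$-basis for the image of the logarithm on $J(\Q_2)$.
This gives a surjection $\log \colon \Jhat(\Q_2) \to \Z_2^g$, defined up to sign for each $d$.
We also write $\log$ for the induced maps on $J(\Q_2)$ and $\calS(J)$.

\section{Good polynomials}

\subsection{Local conditions}

\begin{lemma}
\label{L:local}
Let $p$ be an odd prime, and let $\calL_p \subseteq \HH^1(\Q_p,M)$ be the Kummer image.
\begin{enumerate}[\upshape (a)]
\item If $p \nmid d$ and $p^2 \nmid f_0^2\Delta$, then $\calL_p$ is the group of unramified classes.
\item If $p \nmid d\Delta$, then the unramified classes in $\calL_p$ form a subgroup of index at most~$2$.
\item If $p \nmid f_0\Delta$ and $v_p(d)=1$, then evaluation at a generator of tame inertia maps $\calL_p$ isomorphically to $M^{\Frob_p}$.
\end{enumerate}
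\end{lemma}

\begin{proof}
The binary form $z^{n+1}f(x/z)$ has discriminant $f_0^2\Delta$.
In (a) and (b), its reduction has at most one multiple root, and such a root is double.
So $C$ has a model with geometrically irreducible special fiber having at most one node, of thickness $v_p(f_0^2\Delta)$.
The component group of $J$ is therefore cyclic, and it is trivial in (a) \cite[Section~9.6]{BLR}.
Points on the identity component become divisible by~$2$ over an unramified extension.
This proves (b).
It also proves (a), since both groups there have order $\#J(\Q_p)[2]$.

In (c), a generator $\iota$ of tame inertia acts on $J[2^\infty]$ by $-1$.
Thus $J(\Q_p)/2J(\Q_p)$ is represented by $M^{\Frob_p}$.
The Kummer cocycle of $P \in M^{\Frob_p}$ sends $\iota$ to $-P/2-P/2=P$.
\end{proof}

\subsection{Properties of almost all polynomials}

\begin{proposition}
\label{P:good}
For each $B \ge 2$ there is $c>0$ such that almost all $f \in \calB_X$ satisfy the following.
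\begin{enumerate}[\upshape (G1)]
\item $\Gal(N/\Q)=S_n$.
\item At most $\lambda^2$ primes divide $f_0\Delta$, and at most $1.01\lambda$ primes divide $f_0$. At most $\sqrt{\lambda}$ primes $p$ satisfy $p^2 \mid \Delta$ or $p \mid \gcd(f_0,\Delta)$.
\item $\dim \Cl(L)[2] \le \lambda/100$.
\item Let $K/\Q$ be a Galois extension containing $\sqrt{\Delta}$, of degree at most $B$ and absolute discriminant at most $X^B$. Let $\psi$ be a faithful irreducible character of $\Gal(K/\Q)$. Then for all $t \ge X_0$,
\[
 \Bigl| \sum_{p \le t,\ p \textup{ unramified}} \psi(\Frob_p) \Bigr| \le t \exp\bigl(-c\sqrt{\log t}\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Property (G1) is Hilbert's irreducibility theorem.
In (G2), the bound for $f_0$ is the Hardy--Ramanujan theorem.
For $p \le \sqrt{X}$, the probability that $p \mid f_0\Delta$ is $O(1/p)$.
The probability that $p^2 \mid \Delta$ or $p \mid \gcd(f_0,\Delta)$ is $O(1/p^2)$, because $\Delta$ is an irreducible polynomial in the coefficients.
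Only $O(1)$ larger primes divide $f_0\Delta$.
So (G2) follows from Markov's inequality.

We next prove (G3) for $\calF_X$.
By \cite{BG}, transferred to $\calF_X$ in \cite[Remark~8.11]{PS}, the group $\Sel_2 J_{f,1}$ has bounded average size.
Hence its dimension is almost always at most $\sqrt{\lambda}$.
An unramified quadratic character of $L$ has trivial corestriction to $\Q$, so it defines an everywhere unramified class in $\HH^1(\Q,M)$.
By Lemma~\ref{L:local}(a) and (G2), these classes satisfy the Selmer conditions outside a set of $O(\sqrt{\lambda})$ places.
Thus $\dim \Cl(L)[2]=O(\sqrt{\lambda})$.

For $\calG_X$ it suffices to treat primitive $f$, since the proportion of $f$ with content greater than $c_0$ is $O(c_0^{-n})$.
Let $\mathcal{O} \subseteq L$ be the order of discriminant $\Delta$ attached to $f$.
Let $I_2$ be the $2$-torsion in its group of invertible fractional ideals, and let $u$ be the unit rank of $L$.
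By \cite[Theorem~6(a)]{HSV}, the average of $\#\Cl(\mathcal{O})[2]-2^{-u}\#I_2$ over primitive irreducible $f$ of any given signature, ordered by height, is~$1$.
This quantity is nonnegative, because the kernel of $I_2 \to \Cl(\mathcal{O})[2]$ is $(\mathcal{O}_L^\times/\mathcal{O}^\times)[2]$, of order at most $2^u$.
So it is almost always at most $\lambda$.
The group $I_2$ is a sum of local groups of bounded order, which vanish unless $p^2 \mid \Delta$.
Hence $\dim \Cl(\mathcal{O})[2]=O(\sqrt{\lambda})$ almost always.
Since $\Cl(\mathcal{O})$ surjects onto $\Cl(L)$, (G3) follows.

For (G4) we use \cite[Definition~1.8 and Theorem~1.9]{LOS}, which give the following for $0<\epsilon<1$.
Among the Galois extensions $K/\Q$ of degree at most $B$ and absolute discriminant $\Delta_K \le Q$, all but $Q^{\epsilon+o(1)}$ satisfy the displayed inequality, with $c=c(\epsilon,B)>0$, for every faithful irreducible $\psi$ and every $t \ge (\log \Delta_K)^{2+B/(2\epsilon)}$.
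Take $Q=X^B$ and $\epsilon=1/(10B)$.
The lower bound for $t$ is then less than $X_0$ for large $X$.
The exceptional fields have at most $X^{1/10+o(1)}$ quadratic subfields $\Q(\sqrt{h})$ in total, each with $|h| \le X^B$.
If $\Delta \in h\Q^{\times 2}$, then for each odd prime $p \nmid h$, the reduction of $f$ avoids the polynomials with $(\Delta/p)=-(h/p)$.
These form a proportion $1/2+O(1/p)$ of all polynomials.
The large sieve \cite[Chapter~12]{Serre}, applied to cubes of side $X$, bounds the proportion of such $f$ by $O(X^{-1/2}\log X)$.
Now sum over $h$.
\end{proof}

We choose $B$, in terms of $g$ and $m$, large enough to cover the fields $K$ that arise in our applications of Lemma~\ref{L:Chebotarev} below.
Call $f$ \defi{good} if it satisfies (G1)--(G4).
Through the end of Section~\ref{S:higher}, we fix a good $f$; all estimates are uniform in $f$.
Every nontrivial irreducible character of $S_n$ is faithful on $\Gal(N/\Q)$ or on $\Gal(\Q(\sqrt{\Delta})/\Q)$.
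So (G4) gives the Chebotarev density theorem for $N$, for primes up to any $t \ge X_0$, with an error of $t$ times a negligible quantity.

\subsection{A character sum}

\begin{lemma}
\label{L:Chebotarev}
Let $E$ be a multiquadratic field of degree at most $2^m$, possibly $\Q$, with $E \cap N=\Q$.
Let $c_1,\ldots,c_s \in \HH^1(E,M)$ be linearly independent, with $s=O(1)$.
Let $\sigma \in S_n$, and let $y_1,\ldots,y_s \in M^\sigma$ be not all zero.
Let $h$ be a nonzero integer.
Suppose that there is a set of primes with product $X^{O(1)}$ that contains the primes dividing $2hf_0\Delta$, and outside which $E$ and the $c_i$ are unramified.
Then for $t \ge X_0$,
\[
 \frac{1}{t} \sum_{\QQ} \Bigl(\frac{h}{q}\Bigr) (-1)^{\sum_i y_i \cdot c_i(\QQ)}
\]
is negligible.
Here $\QQ$ ranges over the primes of $NE$ with Frobenius $(\sigma,1) \in S_n \times \Gal(E/\Q)$ that lie above primes $q \le t$ outside that set, and $c_i(\QQ) \in M_\sigma$ is the value of $c_i$ on a Frobenius element at $\QQ$.
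\end{lemma}

\begin{proof}
By adding classes with $y_i=0$, we may assume that the span of the $c_i$ is stable under $\Gal(E/\Q)$.
The $c_i$ restrict to a homomorphism $\Gal(\Qbar/NE) \to M^s$ whose image is an $S_n$-submodule.
If the image were proper, absolute irreducibility would give a nontrivial $\F_2$-combination of the $c_i$ that vanishes over $NE$.
This is impossible since $\HH^1(S_n,M)=0$.
As $M^s$ has no submodule of index~$2$, the homomorphism remains surjective over $NE(\sqrt{h})$.
Let $K$ be the extension of $NE(\sqrt{h})$ that it cuts out, and let $\calN=\Gal(K/NE(\sqrt{h})) \simeq M^s$.
Then $K/\Q$ is Galois, of degree $O(1)$ and absolute discriminant $X^{O(1)}$.

Define $\varphi$ on $\Gal(K/\Q)$ by
\[
 \varphi(\tau)=\frac{\tau\sqrt{h}}{\sqrt{h}}\,(-1)^{\sum_i y_i \cdot c_i(\tau)} \qquad \text{if } \tau|_{NE}=(\sigma,1),
\]
and by $\varphi(\tau)=0$ otherwise.
The sum of $\varphi$ over each coset of $\calN$ is~$0$.
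The same holds for the class function $\varphi^\natural$ obtained by averaging $\varphi$ over conjugation.
The sum in the lemma is $\sum_{q \le t} \varphi^\natural(\Frob_q)$, multiplied by the index of $\langle(\sigma,1)\rangle$ in $\Gal(NE/\Q)$.
Moreover, $\varphi^\natural$ is a combination, with bounded coefficients, of irreducible characters $\psi$ whose kernels do not contain $\calN$.

For such a $\psi$, the group $\ker\psi$ acts trivially by conjugation on $\calN/(\calN \cap \ker\psi)$.
As a $\Gal(K/E)$-module, this quotient is a nonzero power of $M$.
So $\ker\psi \cap \Gal(K/E)$ has trivial image in $S_n$.
The image of $\ker\psi$ is then a normal $2$-subgroup of $S_n$, and hence is trivial.
Thus the fixed field of $\ker\psi$ contains $N$, and (G4) applies to $\psi$.
The $O(\log X)$ omitted primes contribute negligibly.
\end{proof}

\section{Cells of twists}

Put $\kappa=1/\log X$.
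By an \defi{interval} we mean one of the sets $(X_0(1+\kappa)^\nu,X_0(1+\kappa)^{\nu+1}]$ for $\nu \in \Z_{\ge 0}$.

\begin{definition}
Suppose given
\begin{itemize}
\item a nonzero integer $d_0$ with at most $\sqrt{\lambda}$ distinct prime factors, all at most $X_0$;
\item distinct intervals $I_1,\ldots,I_m,I'_1,\ldots,I'_r$, with $r \le 2\lambda$;
\item elements $\sigma_1,\ldots,\sigma_r \in S_n$ such that $R=\sum_a \dim M^{\sigma_a}$ is at least $1.1\lambda$.
\end{itemize}
Let $P_i$ be the set of primes in $I_i$, not dividing $f_0\Delta$, whose Frobenius is an $n$-cycle.
Let $Q_a$ be the set of primes $\qq$ of $N$ with Frobenius $\sigma_a$ that lie above a prime $q \in I'_a$ not dividing $f_0\Delta$.
For
\[
 \omega=(p_1,\ldots,p_m,\qq_1,\ldots,\qq_r) \in \Omega=\prod_i P_i \times \prod_a Q_a,
\]
put $d(\omega)=d_0\,p_1 \cdots p_m\,q_1 \cdots q_r$.
We call $\Omega$ a \defi{cell} if $|d(\omega)| \le D$ for all $\omega$.
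A cell carries the uniform probability measure.
\end{definition}

By the Chebotarev theorem for $N$, each set $P_i$ or $Q_a$ has $\gg t/(\log X)^2$ elements, where $t$ is the upper end of its interval.

\begin{lemma}
\label{L:cells}
The uniform measure on the integers $0<|d| \le D$ differs by $o(1)$ in total variation from a convex combination of the distributions of $d(\omega)$ on cells.
\end{lemma}

\begin{proof}
By \eqref{E:range}, $0.9\lambda \le \log\log D \le \lambda$, while $\log\log X_0=12\log\lambda$.
So almost all $d$ have at most $\sqrt{\lambda}$ distinct prime factors up to $X_0$, and between $0.89\lambda$ and $2\lambda$ larger ones.
The proportion of $d$ divisible by $qq'$ for primes $q,q'$ in the same interval is at most $\sum_I (\sum_{q \in I} 1/q)^2=O(\kappa\lambda)$, the sum being over intervals that meet $[1,D]$.
The proportion sharing a prime factor greater than $X_0$ with $f_0\Delta$ is at most $\lambda^2/X_0$.
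The proportion with $|d|>D(1+\kappa)^{-2\lambda}$ is $O(\kappa\lambda)$.

For each remaining $d$, keep its sign and its $X_0$-smooth part, and let each larger prime factor vary over the primes not dividing $f_0\Delta$ in its interval.
The resulting product sets lie in $[-D,D]$, and any two are equal or disjoint.
On each of them, the Frobenius classes of the varying primes are independent and asymptotically equidistributed in $S_n$.
The mean of $\dim M^\sigma$ over $S_n$ is $\frac12+\cdots+\frac1n \ge \frac{77}{60}$, and $0.89 \cdot \frac{77}{60}>1.14$.
So with probability $1-o(1)$, at least $m$ of the Frobenius classes are $n$-cycles and the dimensions add up to at least $1.1\lambda$.
Now subdivide according to the Frobenius classes, and take $m$ of the intervals with $n$-cycles to be $I_1,\ldots,I_m$.
These contribute nothing to the sum of dimensions.
Finally, every prime $q$ with Frobenius conjugate to $\sigma_a$ lies below the same number of primes $\qq$ with Frobenius $\sigma_a$.
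\end{proof}

Through the end of Section~\ref{S:higher}, we fix a cell $\Omega$.
All estimates are uniform in $\Omega$.

\section{Symbols over multiquadratic fields}

\subsection{Coordinates on cohomology}

Start with the set of places dividing $2f_0\Delta d_0\infty$.
By (G2) and (G3), the classes in $\HH^1(\Q,M)$ unramified outside this set form a space of dimension $O(\lambda^2)$.
By Lemma~\ref{L:Chebotarev} with $E=\Q$ and $\sigma=1$, each nonzero class in this space is locally nontrivial at some prime up to $X_0$.
Adding $O(\lambda^2)$ such primes, we obtain a set $S$ with the following property: the group $V$ of classes unramified outside $S$ injects into
\[
 H_S=\bigoplus_{v \in S} \HH^1(\Q_v,M).
\]
We have $\#S=O(\lambda^2)$, and the product of the primes in $S$ is $X^{O(1)}$.
No prime of $S$ belongs to a set $P_i$ or lies below an element of a set $Q_a$.
The image of $V$ is its own annihilator for an alternating pairing.
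So we may choose a complement $\Lambda \subseteq H_S$ that is also its own annihilator.

Fix a place of $\Qbar$ above each $v \in S$ and above each $\qq \in Q_a$.
Write $\loc_v$ and $\loc_\qq$ for restriction to the corresponding decomposition groups.
For each $\qq \in Q_a$, also fix a generator of tame inertia and a Frobenius element.
Evaluating cocycles on these gives
\[
 \HH^1(\Q_q,M) \simeq H_a := M^{\sigma_a} \oplus M_{\sigma_a}.
\]
Call the first coordinate the \defi{ramification} of the class.
If one class has ramification $y$ and another is unramified with value $\xi \in M_{\sigma_a}$, then their Tate pairing is $y \cdot \xi$.

Call a field $E$ \defi{admissible} if it is generated by square roots of products of primes in $\bigcup P_i$, and every place in $S$ splits completely in $E$.
Then $E \cap N=\Q$, since $N$ is unramified outside $S$.
If $w$ is a place of $E$ above a prime in $\bigcup P_i$, then its Frobenius is an $n$-cycle or the square of one.
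It has no nonzero fixed vector in $M$, because $n$ is odd.
Hence
\begin{equation}
\label{E:silent}
 \HH^1(E_w,M)=0.
\end{equation}
Let $G=\Gal(E/\Q)$.
For $c \in \HH^1(E,M)$ and one of our chosen places $v$ that splits in $E$, put
\[
 \Loc_v c=\sum_{\gamma \in G} \loc_v(\gamma c) \otimes \gamma \in \HH^1(\Q_v,M) \otimes \F_2[G].
\]
This is $G$-equivariant, since $\gamma=\gamma^{-1}$, and it records the localizations of $c$ at all places of $E$ above $v$.

\begin{lemma}
\label{L:coordinates}
Let $E$ be admissible.
Let $\Sigma$ consist of at most one element $\qq_a$ of each $Q_a$, with each $q_a$ split in $E$.
Let $Y_E(\Sigma)$ be the group of classes in $\HH^1(E,M)$ unramified outside $S$ and these primes $q_a$.
Then localization at $S$ and ramification at $\Sigma$ define an isomorphism
\[
 Y_E(\Sigma) \longrightarrow \Bigl( H_S/\Lambda \oplus \bigoplus_{\qq_a \in \Sigma} M^{\sigma_a} \Bigr) \otimes \F_2[G].
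\]
\end{lemma}

\begin{proof}
If the kernel were nonzero, it would contain a nonzero class fixed by the $2$-group $G$.
Since $\HH^0(E,M)=0$, that class would come from $\HH^1(\Q,M)$.
By \eqref{E:silent} for $\Q$, it would be unramified outside $S$.
So it would be an element of $V$ with image in $\Lambda$, and hence zero.
Thus the map is injective.
By Poitou--Tate duality over $E$, the dimension of $Y_E(\Sigma)$ is at least half that of the sum of the local groups above $S$ and $\Sigma$.
This is the dimension of the target.
\end{proof}

For $u \in H_S/\Lambda$ and $x \in M^{\sigma_a}$, let $b_E(u)$ and $b_{E,\qq_a}(x)$ be the preimages of $u \otimes 1$ and $x \otimes 1$.
By uniqueness, they do not depend on the other elements of $\Sigma$.
They are also compatible with corestriction to a subfield $E'$, which corresponds under $\Loc$ to the projection $\F_2[G] \to \F_2[\Gal(E'/\Q)]$.

\subsection{Symbols}

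Let $a \ne b$, and let $\qq \in Q_a$ and $\qq' \in Q_b$ lie above primes that split in $E$.
Their \defi{symbol} is the bilinear map
\[
 [\qq,\qq']_E \colon M^{\sigma_a} \times M^{\sigma_b} \to \F_2[G], \qquad (y,x) \mapsto y \cdot \Loc_\qq b_{E,\qq'}(x).
\]
This makes sense because $b_{E,\qq'}(x)$ is unramified above $q$.
Composing it with the augmentation $\F_2[G] \to \F_2$ gives $[\qq,\qq']_\Q$.

\begin{lemma}
\label{L:reciprocity}
We have $[\qq,\qq']_E(y,x)=[\qq',\qq]_E(x,y)$.
\end{lemma}

\begin{proof}
For $\gamma \in G$, the local pairings of $b_{E,\qq}(y)$ with $\gamma b_{E,\qq'}(x)$ have sum~$0$.
The places above $S$ contribute~$0$, since $\Lambda$ is isotropic.
Above $q$, the second class is unramified and the first is ramified only at the chosen place.
So these places contribute $y \cdot \loc_\qq(\gamma b_{E,\qq'}(x))$.
In the same way, the places above $q'$ contribute $x \cdot \loc_{\qq'}(\gamma b_{E,\qq}(y))$.
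Both classes are unramified everywhere else.
\end{proof}

\begin{proposition}
\label{P:bilinear}
Let $E$ be admissible of degree at most $2^m$, let $a \ne b$, and let $\epsilon \in \{0,1\}$.
Let $\theta$ be a nonzero $\F_2$-linear functional on the space of bilinear maps $M^{\sigma_a} \times M^{\sigma_b} \to \F_2[G]$.
Let $U$ and $U'$ be functions on $Q_a$ and $Q_b$, of absolute value at most~$1$, supported above primes that split in $E$.
Then
\[
 \E_{\qq \in Q_a,\ \qq' \in Q_b}\ U(\qq)\,U'(\qq') \Bigl(\frac{q'}{q}\Bigr)^{\epsilon} (-1)^{\theta([\qq,\qq']_E)}
\]
is negligible.
\end{proposition}

\begin{proof}
Let $(x_i)$ be a basis of $M^{\sigma_b}$.
There are $y_{i,\gamma} \in M^{\sigma_a}$, not all zero, such that
\[
 \theta([\qq,\qq']_E)=\sum_{i,\gamma} y_{i,\gamma} \cdot \bigl(\gamma b_{E,\qq'}(x_i)\bigr)(\QQ),
\]
where $\QQ$ is the prime of $NE$ below the chosen place above $\qq$.
Apply the Cauchy--Schwarz inequality in $\qq$ to remove $U$.
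By positivity, we may then extend the outer sum to all primes $\QQ$ of $NE$ with Frobenius $(\sigma_a,1)$ above elements of $Q_a$.
The square of the absolute value of the average is thus at most
\[
 \E_{\qq',\qq''}\ \frac{|U'(\qq')U'(\qq'')|}{\#Q_a} \Bigl| \sum_{\QQ} \Bigl(\frac{q'q''}{q}\Bigr)^{\epsilon} (-1)^{\sum y_{i,\gamma} \cdot c_{i,\gamma}(\QQ)} \Bigr|,
\]
where $c_{i,\gamma}=\gamma b_{E,\qq'}(x_i)+\gamma b_{E,\qq''}(x_i)$.
The pairs with $q'=q''$ have negligible probability.
For the other pairs, the $c_{i,\gamma}$ are linearly independent, because their ramifications above $q'$ are.
Apply Lemma~\ref{L:Chebotarev} at both ends of $I'_a$, and use the lower bound for $\#Q_a$.
\end{proof}

\section{The first descent}

\subsection{Types}

Put
\[
 A=H_S/\Lambda \oplus \bigoplus_{a=1}^r M^{\sigma_a}, \qquad H=H_S \oplus \bigoplus_{a=1}^r H_a, \qquad s=\dim A=\tfrac12 \dim H=O(\lambda^2).
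\]
Let $\omega \in \Omega$, and let $\Sigma=\{\qq_1,\ldots,\qq_r\}$.
For $\alpha=(u,\bx) \in A$, with $\bx=(x_a)$, write
\[
 b_E(\alpha)=b_E(u)+\sum_a b_{E,\qq_a}(x_a).
\]
We use $b_\Q$ to identify $A$ with $Y_\Q(\Sigma)$.
Localization becomes a map $\phi \colon A \to H$ whose image is its own annihilator.
Let $\calL=\bigoplus \calL_v \subseteq H$ be the sum of the Kummer images for $J=J_{f,d(\omega)}$.
By Lemma~\ref{L:local}(a) and \eqref{E:silent}, we have $\Sel_2 J=\phi^{-1}(\calL)$.
For $T \subseteq S$, let $\Sel_2^T J \subseteq A$ be the group obtained by dropping the conditions at $T$.

The \defi{coarse type} of $\omega$ consists of the following data:
\begin{itemize}
\item the classes of all the $p_i$ and $q_a$ in $\Q_v^\times/\Q_v^{\times 2}$ for $v \in S$, which we call the \defi{square classes at $S$};
\item the Legendre symbols $(p_i/q_a)$, and $(q_b/q_a)$ for $b \ne a$;
\item for each $a$, certain data depending only on $\qq_a$: the pairing on $H_a$; the Kummer image in $H_a$ for $v_{q_a}(d)=1$, as a function of the Legendre symbol of $d/q_a$; and the maps $u \mapsto \loc_{\qq_a} b_\Q(u)$, $x \mapsto \loc_S b_{\Q,\qq_a}(x)$ and $x \mapsto \loc_{\qq_a} b_{\Q,\qq_a}(x)$.
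\end{itemize}
The \defi{type} of $\omega$ consists of its coarse type and the symbols $[\qq_a,\qq_b]_\Q$ for $a<b$.
There are $\exp(O(\lambda^4))$ types.
The coarse type determines $\calL$ and the pairing on $H$.
By Lemma~\ref{L:reciprocity}, the type determines $\phi$ as well.

Fix all coordinates of $\omega$ except $\qq_a$ and $\qq_b$.
By quadratic reciprocity, the indicator function of a coarse type then has the form
\begin{equation}
\label{E:shape}
 U(\qq_a)\,U'(\qq_b) \cdot \tfrac12 \Bigl( 1 \pm \Bigl(\frac{q_b}{q_a}\Bigr) \Bigr),
\end{equation}
with $U$ and $U'$ taking values in $\{0,1\}$.
The indicator function of a type is a function of this form, times the indicator function of one value of $[\qq_a,\qq_b]_\Q$.

\begin{lemma}
\label{L:independent}
Up to a negligible error in total variation, the symbols $[\qq_a,\qq_b]_\Q$ for $a<b$ are uniformly distributed, independent, and independent of the coarse type.
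\end{lemma}

\begin{proof}
A nontrivial character of the tuple of symbols is nontrivial on the symbol of some pair $a<b$.
Fix the other coordinates.
By \eqref{E:shape} and Proposition~\ref{P:bilinear} with $E=\Q$, the product of this character with the indicator function of any coarse type has negligible average.
Now use Fourier inversion.
\end{proof}

\subsection{Counting Selmer elements}

For $\bx \in \bigoplus M^{\sigma_a}$, define
\[
 \calY_\bx=\Bigl\{\by \in \bigoplus M^{\sigma_a} : y_a \otimes x_b=x_a \otimes y_b \text{ for all } a \ne b\Bigr\}.
\]
If $\bx$ has exactly one nonzero component $x_a$, then $\calY_\bx=M^{\sigma_a}$.
A nonzero pure tensor over $\F_2$ determines its factors, so
\begin{equation}
\label{E:two}
 \calY_\bx=\{0,\bx\} \qquad \text{if $\bx$ has at least two nonzero components.}
\end{equation}

\begin{proposition}
\label{P:first}
Let $T \subseteq S$ be a set of primes of bounded size.
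\begin{enumerate}[\upshape (a)]
\item With probability $1-o(1)$, every nonzero element of $\Sel_2^T J$ is ramified at two or more of the primes $q_a$.
\item Let $0<\vartheta \le 1$. For $p \in T$, let $\Xi_p \subseteq \calL_p$ be a subset depending only on the class of $d(\omega)$ in $\Q_p^\times/\Q_p^{\times 2}$, with $\#\Xi_p \le \vartheta\,\#\calL_p$.
Then the expected number of nonzero $\alpha \in \Sel_2 J$ with $\loc_p \alpha \in \Xi_p$ for all $p \in T$ is at most $2\vartheta^{\#T}+o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with a consequence of Lemma~\ref{L:Chebotarev}.
Let $c \in V$ and $\by \in \bigoplus M^{\sigma_a}$ be nonzero.
Then
\begin{equation}
\label{E:single}
 \E \Bigl( \one[\text{given square classes at $S$}] \cdot (-1)^{\sum_a y_a \cdot c(\qq_a)} \Bigr) \quad \text{is negligible.}
\end{equation}
To see this, choose $a$ with $y_a \ne 0$, and average over $\qq_a$ alone.
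The condition on $q_a$ can be expanded in the characters $(h/q_a)$, for squarefree $h$ with all prime factors in $S$.
Lemma~\ref{L:Chebotarev} applies to each term.

We now count elements $\alpha=(u,\bx)$ according to $\bx$.
First let $\bx=0$, so that $\alpha \in V$.
The classes in $L^\times/L^{\times 2}$ with even valuation at every prime form a space of dimension at most $n+\lambda/100$, by (G3).
Consider the classes in $V$ that satisfy the Selmer conditions at $S \setminus T$.
Unramified classes have even valuations.
So by Lemma~\ref{L:local} and (G2), requiring even valuations imposes at most $n$ conditions at each of $O(\sqrt{\lambda})$ primes, at most one condition at each other prime dividing $f_0$, and none elsewhere.
Hence there are at most $2^{1.03\lambda}$ such classes.
The set of them depends only on the square classes at $S$.
By Lemma~\ref{L:local}(c), such a class lies in $\Sel_2^T J$ only if it is locally trivial at every $q_a$.
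For a nonzero class, \eqref{E:single} shows that this event has probability $2^{-R}$ and is independent of the square classes at $S$, up to a negligible error.
Since $R \ge 1.1\lambda$, the expected number of nonzero elements of $\Sel_2^T J$ with $\bx=0$ is $o(1)$.

Next fix $\bx \ne 0$.
We have
\[
 \loc_S \alpha=\loc_S b_\Q(u)+\sum_a \loc_S b_{\Q,\qq_a}(x_a).
\]
As $u$ varies, the first term runs once through the image of $V$.
The second term lies in $\Lambda$, which is dual to $V$.
By global reciprocity, its pairing with $c \in V$ is $\sum_a x_a \cdot c(\qq_a)$.
So by \eqref{E:single}, it is uniformly distributed in $\Lambda$ and independent of the square classes at $S$, up to a negligible error.
Therefore, if $\Xi \subseteq H_S$ depends only on the square classes at $S$, then
\begin{equation}
\label{E:at S}
 \E\,\#\{u : \loc_S(u,\bx) \in \Xi\}=\frac{\E\,\#\Xi}{\#\Lambda}+\text{negligible}.
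\end{equation}
Note that $\#\Lambda=\prod_{v \in S} \#\calL_v$.

Whether $\loc_S(u,\bx) \in \Xi$ depends only on the coarse type.
Given $\alpha$ and the coarse type, Lemma~\ref{L:local}(c) shows that the Selmer conditions at the $q_a$ prescribe the vector
\[
 \Bigl( \sum_{b \ne a} [\qq_a,\qq_b]_\Q(\,\cdot\,,x_b) \Bigr)_a \in \bigoplus_a M_{\sigma_a}.
\]
By Lemma~\ref{L:reciprocity}, its pairing with $\by$ is $\sum_{a<b} [\qq_a,\qq_b]_\Q(y_a \otimes x_b+x_a \otimes y_b)$.
For independent uniform symbols, the vector is therefore uniformly distributed in the annihilator of $\calY_\bx$.
It takes any given value with probability at most $2^{-R}\,\#\calY_\bx$.
By Lemma~\ref{L:independent} and \eqref{E:at S}, the expected number of $u$ such that $(u,\bx)$ satisfies the conditions at all $q_a$ and localizes into $\Xi$ is at most
\[
 2^{-R}\,\#\calY_\bx \cdot \frac{\E\,\#\Xi}{\#\Lambda}+\text{negligible}.
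\]

For the conditions defining $\Sel_2^T J$, we have $\#\Xi/\#\Lambda=O(1)$.
So the $O(\lambda)$ vectors $\bx$ with one nonzero component contribute $O(\lambda 2^{-R})=o(1)$.
This proves (a).
In (b), we have $\#\Xi/\#\Lambda \le \vartheta^{\#T}$.
By \eqref{E:two}, the remaining vectors $\bx$, of which there are fewer than $2^R$, contribute at most $2\vartheta^{\#T}+o(1)$.
\end{proof}

\section{Higher descents}
\label{S:higher}

\subsection{Lifting the first descent}

\begin{lemma}
\label{L:lifting}
Let $G$ be a finite abelian group, and let $\Gamma$ be a $\Z_2[G]$-module that is free of finite rank over $\Z_2$.
Suppose given $G$-homomorphisms
\[
 \bar z \colon \Gamma/2\Gamma \hookrightarrow \F_2[G]^s, \qquad \bar\Phi \colon \F_2[G]^s \to \F_2[G]^{s'}, \qquad \ell \colon \Gamma \to \Z_2[G]^{s'},
\]
with $\bar z$ injective and $\bar\Phi\bar z=\ell \bmod 2$.
Then $\bar z$ and $\bar\Phi$ lift to $G$-homomorphisms $z \colon \Gamma \to \Z_2[G]^s$ and $\Phi \colon \Z_2[G]^s \to \Z_2[G]^{s'}$ with $\Phi z=\ell$.
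\end{lemma}

\begin{proof}
For any $\Z_2[G]$-module $\Gamma'$, taking the coefficient of the identity gives a natural isomorphism $\Hom_G(\Gamma',\Z_2[G]) \simeq \Hom(\Gamma',\Z_2)$, and likewise with $\F_2$ in place of $\Z_2$.
So $\bar z$ has a lift $z$.
Since $\bar z$ is injective, $z$ is a split injection of $\Z_2$-modules.
Let $\Phi_0$ be any lift of $\bar\Phi$, and write $\ell-\Phi_0 z=2\eta$.
By the isomorphism above, $\eta=\Phi_1 z$ for some $G$-homomorphism $\Phi_1$.
Take $\Phi=\Phi_0+2\Phi_1$.
\end{proof}

Fix a basis of $A$, so that $A=\F_2^s$.
For each type, choose a linear map
\[
 \pi=(\pi_0,\pi_1) \colon H \to \F_2^s \oplus \F_2^g
\]
such that $\ker\pi_0=\calL$, and such that $\pi_1$ factors through $\HH^1(\Q_2,M)$ and equals $\log \bmod 2$ on $\calL_2$.
Then $\pi$ is surjective, and it kills $\calL_v$ for $v \ne 2$.

For $1 \le j \le m$, a \defi{$j$-cube} is a family $(\omega_\epsilon)_{\epsilon \in \{0,1\}^j}$ in $\Omega$ of the following form.
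For each $i \le j$ there are primes $p_i^0 \ne p_i^1$ in $P_i$ such that the $i$th coordinate of $\omega_\epsilon$ is $p_i^{\epsilon_i}$.
The other coordinates do not depend on $\epsilon$.
If all the $\omega_\epsilon$ have the same type, then
\[
 E'=\Q\Bigl(\sqrt{p_1^0p_1^1},\ldots,\sqrt{p_j^0p_j^1}\Bigr)
\]
is admissible, and every $q_a$ splits in it.
In that case, let $\gamma^* \in \Gal(E'/\Q)$ be the element that negates all $j$ square roots.
Define $\phi^* \colon A \to H$ by $\phi^*(\alpha)=\loc(\gamma^* b_{E'}(\alpha))$.

\begin{proposition}
\label{P:matrix}
One can attach to each $\omega \in \Omega$ an $(s+g) \times s$ matrix $\Phi(\omega)$ over $\Z_2$ so that the following hold.
\begin{enumerate}[\upshape (a)]
\item The reduction of $\Phi(\omega)$ modulo~$2$ is $\pi\phi$.
\item If $\xi \in \calS(J_{f,d(\omega)})$ has image $\alpha \in \Sel_2 J_{f,d(\omega)} \subseteq A$, then $\alpha$ has a lift $z \in \Z_2^s$ with $\Phi(\omega)z=(0,\log\xi)$.
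\item For each $j$-cube whose vertices all have the same type,
\[
 \sum_\epsilon (-1)^{\epsilon_1+\cdots+\epsilon_j}\,\Phi(\omega_\epsilon) \equiv 2^j\,\pi\phi^* \pmod{2^{j+1}}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Partition $\Omega$ according to the type and the tuple $(\qq_a)$.
Once $(\qq_a)$ is fixed, the type imposes separate conditions on the individual $p_i$.
So each part has the form $P'_1 \times \cdots \times P'_m \times \{(\qq_a)\}$.
We define $\Phi(\omega)$ on one part at a time.

Let $E$ be generated by all $\sqrt{pp'}$ with $p$ and $p'$ in the same $P'_i$.
It is admissible, and each $q_a$ splits in it; its degree may be very large.
Choose $\omega^0$ in the part, and put $J^0=J_{f,d(\omega^0)}$.
Let $\Gamma$ be the inverse limit of the $2^k$-Selmer groups of $J^0$ over $E$.
By \eqref{E:silent} and Lemma~\ref{L:coordinates}, we have an injection
\[
 \bar z \colon \Gamma/2\Gamma \hookrightarrow Y_E(\Sigma) \simeq \F_2[G]^s.
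\]
Let $\bar\Phi$ be $\Loc \colon Y_E(\Sigma) \to H \otimes \F_2[G]$ followed by $\pi \otimes 1$.
Let $\ell(\xi)=\sum_\gamma (0,\log \loc_2(\gamma\xi))\,\gamma$.
The localizations of Selmer elements lie in $\calL$, so $\bar\Phi\bar z=\ell \bmod 2$.
Lemma~\ref{L:lifting} now gives $z$ and a matrix $\Phi=\sum_\gamma \Phi_\gamma\gamma$ over $\Z_2[G]$.
For $\omega$ in our part, let $\chi_\omega \colon G \to \{\pm1\}$ be the character of $\sqrt{d(\omega)/d(\omega^0)}$, and define
\[
 \Phi(\omega)=\sum_\gamma \chi_\omega(\gamma)\,\Phi_\gamma.
\]

The reduction of $\Phi(\omega)$ is the augmentation of $\bar\Phi$.
This equals $\pi\phi$, by compatibility with corestriction, so (a) holds.

There is an isomorphism $J_{f,d(\omega)} \simeq J^0$ over $E$ that is the identity on $M$.
It carries the element $\xi$ in (b) to some $\xi' \in \Gamma$ on which $G$ acts by $\chi_\omega$.
Put $\nu=\sum_\gamma \chi_\omega(\gamma)\gamma$.
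Then $z(\xi')=z_1\nu$ for some $z_1 \in \Z_2^s$ that reduces to $\alpha$, and $\ell(\xi')=(0,\pm\log\xi)\,\nu$.
Since $\Phi\nu=\Phi(\omega)\nu$, the identity $\Phi z=\ell$ gives $\Phi(\omega)z_1=(0,\pm\log\xi)$.
This proves (b), with $z=\pm z_1$.

A cube as in (c) lies in a single part.
Let $\eta_i$ be the character of $\sqrt{p_i^0p_i^1}$.
Then
\[
 \sum_\epsilon (-1)^{\epsilon_1+\cdots+\epsilon_j}\,\chi_{\omega_\epsilon}(\gamma)=\pm\prod_{i \le j} (1-\eta_i(\gamma)),
\]
which is $\pm2^j$ if $\gamma$ restricts to $\gamma^*$, and $0$ otherwise.
So modulo $2^{j+1}$, the sum in (c) is $2^j$ times the coefficient of $\gamma^*$ in the projection of $\bar\Phi$ to $\F_2[\Gal(E'/\Q)]$.
By compatibility with corestriction, this coefficient is $\pi\phi^*$.
\end{proof}

\subsection{An exponential sum}

\begin{proposition}
\label{P:exponential}
Fix a type $\ty$ and an integer $j$ with $1 \le j \le m$.
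Let $\alpha \in A$ and $\beta \in H$ have ramification vectors $\bx$ and $\by$, with $\by \notin \calY_\bx$.
Let $\Theta$ be a $\Z_2$-linear functional on $(s+g) \times s$ matrices whose reduction modulo~$2$ sends $\pi\psi$ to $\langle\beta,\psi(\alpha)\rangle$ for every $\psi \in \Hom(A,H)$.
Then the function
\[
 W(\omega)=\one[\omega \textup{ has type } \ty] \cdot \ee\bigl(\Theta(\Phi(\omega))/2^{j+1}\bigr)
\]
has negligible average on $\Omega$.
\end{proposition}

\begin{proof}
Apply the Cauchy--Schwarz inequality $j$ times, doubling $p_1,\ldots,p_j$ in turn; this is the usual bound by a box norm \cite{Gowers}.
It shows that $|\E W|^{2^j}$ is at most the average over $j$-cubes of the product of the values $W(\omega_\epsilon)$, conjugated at the vertices with $\sum \epsilon_i$ odd.
There is also a negligible error from the choices with $p_i^0=p_i^1$.
By Proposition~\ref{P:matrix}(c), the product equals
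\begin{equation}
\label{E:cube product}
 \one[\text{all $\omega_\epsilon$ have type $\ty$}] \cdot (-1)^{\langle\beta,\phi^*(\alpha)\rangle}.
\end{equation}

Choose $a \ne b$ such that $\rho=y_a \otimes x_b+x_a \otimes y_b$ is nonzero.
Fix all the data of the cube except $\qq_a$ and $\qq_b$.
This fixes $E'$.
We may assume that $E'$ is admissible and split at the fixed primes $q_c$, since otherwise \eqref{E:cube product} vanishes.
For the same reason, only $\qq_a$ and $\qq_b$ above primes split in $E'$ matter.

Expand $\langle\beta,\phi^*(\alpha)\rangle$ as a sum over the components of $\beta$ and of $\alpha$.
Only two terms depend on both $\qq_a$ and $\qq_b$, namely
\[
 y_a \cdot \loc_{\qq_a}\bigl(\gamma^* b_{E',\qq_b}(x_b)\bigr) \qquad \text{and} \qquad y_b \cdot \loc_{\qq_b}\bigl(\gamma^* b_{E',\qq_a}(x_a)\bigr).
\]
By Lemma~\ref{L:reciprocity}, their sum is $\theta^*([\qq_a,\qq_b]_{E'})$, where $\theta^*(Z)$ is the coefficient of $\gamma^*$ in $Z(\rho)$.

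The indicator function in \eqref{E:cube product} is a function of the form \eqref{E:shape}, times the indicator function of one value of $[\qq_a,\qq_b]_\Q$.
The latter is an average of functions $\pm(-1)^{\theta_0([\qq_a,\qq_b]_{E'})}$, where $\theta_0$ factors through the augmentation.
Each functional $\theta^*+\theta_0$ is nonzero: it takes the value~$1$ on $Z_0 \cdot (1+\gamma^*)$ for any $\F_2$-valued form $Z_0$ with $Z_0(\rho)=1$.
By Proposition~\ref{P:bilinear}, the average of \eqref{E:cube product} over $\qq_a$ and $\qq_b$ is negligible.
\end{proof}

\subsection{The directions of Selmer elements}

We view points of $\PP^{g-1}(\Z/2^{m+1}\Z)$ as \defi{lines}, that is, as direct summands of rank~$1$ in $(\Z/2^{m+1}\Z)^g$.
There are $(2^g-1)2^{m(g-1)}$ of them.

\begin{theorem}
\label{T:directions}
Let $Z \subseteq \PP^{g-1}(\Z/2^{m+1}\Z)$.
For $\omega \in \Omega$, let $J=J_{f,d(\omega)}$.
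The probability that there exists $\xi \in \calS(J) \setminus 2\calS(J)$ with $\log\xi \bmod 2^{m+1}$ on a line in $Z$ is at most
\[
 2\,\#Z \cdot 2^{-m(g-1)}+o(1).
\]
\end{theorem}

\begin{proof}
The subgroups $\Sel_2 J$ and $\Sel_2^{\{2\}} J$ of $A$ depend only on the type.
By Proposition~\ref{P:first}(a), we may restrict to types $\ty$ for which every nonzero element of $\Sel_2^{\{2\}} J$ is ramified at two or more of the $q_a$.
Fix such a type, a nonzero $\alpha=(u,\bx) \in \Sel_2 J$, and a line $\tau \in Z$.

Choose a surjection $\varpi \colon \Z_2^g \to \Z_2^{g-1}$ whose kernel reduces to $\tau$.
Let $\Psi(\omega)=(1 \oplus \varpi)\Phi(\omega)$, an $(s+g-1) \times s$ matrix.
Let $\calE_j$ be the event that $\omega$ has type $\ty$ and that $\alpha$ has a lift $z \in \Z_2^s$ with $\Psi(\omega)z \equiv 0 \pmod{2^j}$.
If $\omega$ has type $\ty$ and $\alpha$ lifts to $\xi \in \calS(J)$ with $\log\xi \bmod 2^{m+1} \in \tau$, then $\calE_{m+1}$ holds, by Proposition~\ref{P:matrix}(b).
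We claim that
\begin{equation}
\label{E:step}
 \Prob(\calE_{j+1}) \le 2^{1-g}\,\Prob(\calE_j)+\text{negligible} \qquad \text{for } 1 \le j \le m.
\end{equation}
This gives $\Prob(\calE_{m+1}) \le 2^{-m(g-1)}\Prob(\text{type } \ty)+\text{negligible}$.
The theorem follows on summing over $\ty$, $\alpha$ and $\tau$, and using Proposition~\ref{P:first}(b) with $T=\emptyset$.

It remains to prove \eqref{E:step}.
There are $\exp(O(\lambda^4))$ matrices modulo $2^j$.
So it suffices to prove the inequality after intersecting both events with the event $\Psi(\omega) \equiv \Psi_0 \pmod{2^j}$, for a matrix $\Psi_0$ that occurs on $\calE_j$.

The matrix $\Psi_0$ kills a primitive vector modulo $2^j$.
So its Smith normal form over $\Z/2^j\Z$ has at most $s-1$ nonzero entries.
Hence the row vectors $w \in \Z_2^{s+g-1}$ with $w\Psi_0 \equiv 0 \pmod{2^j}$ have reductions $\bar w$ filling a space of dimension at least~$g$ over $\F_2$.
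For such a $w$, define $\beta_w \in H$ by
\[
 \langle\beta_w,\,\cdot\,\rangle=\bar w \circ (1 \oplus \varpi) \circ \pi.
\]
The map $\bar w \mapsto \beta_w$ is injective, because $(1 \oplus \varpi) \circ \pi$ is surjective.
By Proposition~\ref{P:matrix}(a), $\beta_w$ annihilates $\phi(A)$, so $\beta_w=\phi(\alpha_w)$ for a unique $\alpha_w \in A$.
Also, $\beta_w$ annihilates $\calL_v$ for $v \ne 2$, so $\alpha_w \in \Sel_2^{\{2\}} J$.

The $\alpha_w$ fill a space of dimension at least $g$.
So we can choose $w_1,\ldots,w_{g-1}$ such that the $\alpha_{w_i}$ are linearly independent and their span does not contain $\alpha$.
For $I \subseteq \{1,\ldots,g-1\}$, put $w_I=\sum_{i \in I} w_i$.
If $I \ne \emptyset$, then $\alpha_{w_I}$ and $\alpha_{w_I}-\alpha$ are nonzero elements of $\Sel_2^{\{2\}} J$.
By our restriction on $\ty$, the ramification vector of $\beta_{w_I}$ is therefore neither $0$ nor $\bx$.
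By \eqref{E:two}, it lies outside $\calY_\bx$.

Fix any lift $z_0$ of $\alpha$, and suppose that $\Psi(\omega) \equiv \Psi_0 \pmod{2^j}$.
Then $w_i\Psi(\omega) \equiv 0 \pmod{2^j}$.
Thus $w_i\Psi(\omega)z_0$ is divisible by $2^j$, and its class modulo $2^{j+1}$ does not depend on the lift $z_0$.
If $\calE_{j+1}$ holds, this class is~$0$ for every $i$.
So on the event that $\omega$ has type $\ty$ and $\Psi(\omega) \equiv \Psi_0 \pmod{2^j}$, we have
\[
 \one[\calE_{j+1}] \le 2^{1-g} \sum_I \ee\bigl(w_I\Psi(\omega)z_0/2^{j+1}\bigr).
\]
Multiply by the indicator function of that event, and average over $\Omega$.
The term $I=\emptyset$ gives the main term of \eqref{E:step}.
For $I \ne \emptyset$, write the indicator function of $\Psi(\omega) \equiv \Psi_0 \pmod{2^j}$ as an average of functions $\ee(\Theta'(\Psi(\omega)-\Psi_0)/2^j)$, over linear functionals $\Theta'$.
We obtain the averages of Proposition~\ref{P:exponential}, with
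\[
 \Theta(\Phi)=w_I(1 \oplus \varpi)\Phi z_0+2\,\Theta'\bigl((1 \oplus \varpi)\Phi\bigr) \qquad \text{and} \qquad \beta=\beta_{w_I}.
\]
These are negligible.
\end{proof}

\section{Local points in families}

\subsection{The directions of $2$-adic points}

Let $e \ge 1$ and $k \ge 0$.
Consider the points $P$ in the image of $(\Sym^e C_{f,d})(\Q_2)$ for which $\log P$ is a nonzero element of $2^k\Z_2^g$.
Each determines a point of $\PP^{g-1}(\Q_2)$.
Let $Z_{e,k,m}(f,d) \subseteq \PP^{g-1}(\Z/2^{m+1}\Z)$ be the set of reductions of these points.
It depends on $d$ only through its class in $\Q_2^\times/\Q_2^{\times 2}$, and its size does not depend on the basis used to define $\log$.

\begin{lemma}
\label{L:small}
Let $\epsilon>0$, and fix $d \in \Q_2^\times$.
Suppose either that $e \le g-2$ and $k=0$, or that $e=g-1$ and $k$ is large enough in terms of $\epsilon$.
Then for all sufficiently large $m$,
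\[
 \limsup_{X \to \infty}\ \E_{f \in \calB_X}\ \#Z_{e,k,m}(f,d) \cdot 2^{-m(g-1)} \le \epsilon.
\]
\end{lemma}

\begin{proof}
The $f \in \calB_X$ become equidistributed in $\Z_2^{n+1}$, or in $\Z_2^n$ in the monic case.
The quantity being averaged is less than $2^g$.
By \cite[Proposition~8.2]{PS}, each $f$ with $f_0\Delta \ne 0$ lies in a ball $U$ over which the logarithms can be normalized to form a single analytic map that sends each fiber of the Jacobian onto $\Z_2^g$.
Finitely many disjoint balls of this kind cover as much of the measure as we like.
So it suffices to treat one ball $U$, of dimension $u$, say.

Let $\calW$ be the set of pairs $(f,P)$ with $f \in U$ and $P \in (\Sym^e C_{f,d})(\Q_2)$.
It is a compact analytic manifold of dimension $u+e$.
Let $\calW' \subseteq \calW \times \PP^{g-1}(\Q_2)$ be the graph of the direction of $\log$, over the set where $\log \ne 0$.
This set is subanalytic.
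We use the dimension theory of such sets \cite[Section~3]{DvdD}: projection does not increase dimension, the complement of a nonempty set in its closure has smaller dimension than the set, and sets of less than full dimension have measure~$0$.

Let $\calZ_k$ be the image in $U \times \PP^{g-1}(\Q_2)$ of the part of $\overline{\calW'}$ where $\log \in 2^k\Z_2^g$.
The $\calZ_k$ are compact and decrease with $k$.
We have $\dim \calZ_0 \le u+e$.
By compactness, $\bigcap_k \calZ_k$ is the image of $\overline{\calW'} \setminus \calW'$, so it has dimension at most $u+e-1$.
Thus $\calZ_0$ has measure~$0$ if $e \le g-2$, and the measure of $\calZ_k$ tends to~$0$ if $e=g-1$.

The union of the residue classes modulo $2^{m+1}$ that meet $\calZ_k$ has measure tending to that of $\calZ_k$ as $m \to \infty$.
Its fiber over $f$ contains all the classes in $Z_{e,k,m}(f,d)$, and depends only on $f \bmod 2^{m+1}$.
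The lemma follows.
\end{proof}

\subsection{Primes dividing the leading coefficient}

In this subsection $g=2$ and $k \ge 2$.
For an odd prime $p$ and $j \ge 0$, define $\Xi_{p,j} \subseteq \calL_p$ to be the set of classes modulo~$2$ of those $\xi \in \Jhat(\Q_p)$ for which $2^j\xi$ lies in the image of $C(\Q_p)$.

Call $p$ \defi{$k$-useful} for $f$ if the following hold:
\begin{itemize}
\item $p \equiv -1 \pmod{2^{k+1}}$, $v_p(f_0)=1$ and $p \nmid \Delta$, so that $\bar f=f \bmod p$ is a separable quartic;
\item the group of $\F_p$-points on the Jacobian of $y^2=\bar f(x)$ contains $\Z/2\Z \times \Z/2^k\Z$.
\end{itemize}
For $p \equiv -1 \pmod{2^{k+1}}$, the second property is preserved by quadratic twisting.
Indeed, the twist also has full $2$-torsion.
The orders of the two groups add up to $2p+2$, so both are divisible by $2^{k+1}$.
Neither group contains $(\Z/4\Z)^2$, since $p \equiv 3 \pmod 4$.

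\begin{lemma}
\label{L:useful}
If $p$ is $k$-useful for $f$ and $p \nmid d$, then $\#\Xi_{p,j} \le \frac{15}{16}\,\#\calL_p$ for $0 \le j<k$.
\end{lemma}

\begin{proof}
Since $\#\calL_p \le 16$, we need only show that $\Xi_{p,j} \ne \calL_p$.
Near $\infty$, the curve has the equation $dv^2=t(f_0+f_1t+\cdots)$, with $t=1/x$.
Blowing up the point $t=v=p=0$ gives a regular model.
Its special fiber consists of the genus~$1$ curve $B_p \colon dy^2=\bar f(x)$ and a smooth conic, meeting transversally in two geometric points.
The point $\infty$ reduces to the conic.

By \cite[Sections~9.5 and~9.6]{BLR}, the component group of $J$ has order~$2$, and the identity component is $\Pic^0$ of this model.
Write $\Jhat=\Jhat(\Q_p)$, a finite $2$-group, and let $\Jhat^0$ be the subgroup of index~$2$ coming from the identity component.
Restriction of line bundles to $B_p$ gives a homomorphism
\[
 \rho \colon \Jhat^0 \to (\Jac B_p)(\F_p) \otimes \Z_2.
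\]
It is surjective by Hensel's lemma and Lang's theorem.
Let $P \in C(\Q_p)$.
If $P$ reduces to $B_p$, then $P-\infty$ has odd degree on each component, so it lies outside $\Jhat^0$.
If $P$ reduces to the conic, then $P-\infty$ lies in $\ker\rho$.
So every element of $\Jhat^0$ that comes from $C(\Q_p)$ lies in $\ker\rho$.

Suppose that $1 \le j<k$.
Then $\Xi_{p,j}$ lies in the image of the kernel of $\xi \mapsto \rho(2^j\xi)$.
This homomorphism on $\Jhat$ is nonzero, since the target of $\rho$ has an element of order $2^k$.
Its kernel is thus a proper subgroup of $\Jhat$, and so does not surject onto $\Jhat/2\Jhat$.

Suppose that $j=0$.
The group $\rho(2\Jhat^0)$ has index~$4$ in the target of $\rho$, so $\rho(2\Jhat)$ has index at least~$2$.
Choose $\xi \in \Jhat^0$ with $\rho(\xi) \notin \rho(2\Jhat)$.
Then $\xi+2\Jhat$ lies in $\Jhat^0$ and misses $\ker\rho$, so the class of $\xi$ is not in $\Xi_{p,0}$.
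\end{proof}

\begin{lemma}
\label{L:many useful}
Fix $k$, $\nu$ and $p_0$.
Almost all $f \in \calG_X$ have at least $\nu$ primes greater than $p_0$ that are $k$-useful.
\end{lemma}

\begin{proof}
Let $p \equiv -1 \pmod{2^{k+1}}$ be large.
The modular curve that parametrizes elliptic curves with an embedding of $\Z/2\Z \times \Z/2^k\Z$ is geometrically irreducible over $\F_p$.
So it has at least $p/2$ points over $\F_p$.
It maps to the Legendre line with degree bounded in terms of $k$.
Hence there are $\gg_k p$ values $\mu \in \F_p$ such that one, and therefore each, quadratic twist of $y^2=x(x-1)(x-\mu)$ has a rational subgroup $\Z/2\Z \times \Z/2^k\Z$.
There are $\gg_k p^5$ quartics with four distinct roots in $\F_p$ whose cross-ratio is such a $\mu$.
For these, the Jacobian of $y^2=\bar f(x)$ is one of those twists.

Thus being $k$-useful is a condition on $f \bmod p^2$ of probability $\gg_k 1/p$.
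The conditions at finitely many primes are asymptotically independent as $X \to \infty$.
The sum of $1/p$ over our progression diverges, and the lemma follows.
\end{proof}

\section{The main results}

\subsection{Short ranges of twists}

\begin{theorem}
\label{T:main}
Suppose that one of the following holds:
\begin{enumerate}[\upshape (i)]
\item $g \ge 3$, $e=g-2$, and $\calB_X$ is $\calF_X$ or $\calG_X$;
\item $g=2$, $e=1$, and $\calB_X=\calG_X$.
\end{enumerate}
Let $X \to \infty$ with $\exp((\log X)^{9/10}) \le D \le X$.
Then for almost all pairs $(f,d)$ with $f \in \calB_X$ and $0<|d| \le D$, the curve $C \colon dy^2=f(x)$ has no unexpected point of degree at most $e$.
In particular, $C(\Q)=\{\infty\}$.
\end{theorem}

\begin{proof}
Let $\epsilon>0$.
In case~(i), put $k=0$.
In case~(ii), choose $k \ge 2$ large enough for Lemma~\ref{L:small} to apply to all eight classes in $\Q_2^\times/\Q_2^{\times 2}$.
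Next choose $m$ large enough for that lemma, and such that $2^{-m(g-1)} \le \epsilon$.
Let $Z(f)$ be the union of the sets $Z_{e,k,m}(f,d)$ over the eight classes of $d$, together with one arbitrary line.
Then
\begin{equation}
\label{E:Z small}
 \E_{f \in \calB_X}\ \#Z(f) \cdot 2^{-m(g-1)} \le 9\epsilon+o(1).
\end{equation}
By Proposition~\ref{P:good}, we may assume that $f$ is good.
By Lemma~\ref{L:cells}, we may draw $d$ from a cell.

In case~(ii), also choose $\nu$ with $2k(15/16)^\nu \le \epsilon$.
By Lemma~\ref{L:many useful}, we may assume that $f$ has a set $T$ of $\nu$ primes greater than $\nu/\epsilon$ that are $k$-useful.
We take the smallest such primes.
The proof of that lemma shows that, for almost all $f$, they are less than $X_0$.
Discard the cells in which $d_0$ is divisible by one of them; this costs probability at most $\epsilon+o(1)$.
Since the primes in $T$ divide $f_0$, they lie in $S$.

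For $d$ in a cell, $J(\Q)$ is torsion-free.
It has no $2$-torsion by (G1).
At each of $q_1$ and $q_2$, inertia acts by $-1$ on the torsion of order prime to that prime, and this excludes torsion of odd order.
So $J(\Q)$ injects into $\calS(J)$.

Suppose that $C$ has an unexpected point $P$ of degree $e' \le e$.
A function whose only pole is at $\infty$, of order less than $n$, is a polynomial in $x$.
Hence $P-e'\infty$ is nonzero in $J(\Q)$.
It is the image of $P+(e-e')\infty \in (\Sym^e C)(\Q)$.
Write its image in $\calS(J)$ as $2^j\xi$, with $\xi \notin 2\calS(J)$.

If $j \ge k$, then either $\log\xi=0$ or the direction of $\log\xi$ reduces into $Z_{e,k,m}(f,d)$.
Either way, $\log\xi \bmod 2^{m+1}$ lies on a line in $Z(f)$.
By Theorem~\ref{T:directions} and \eqref{E:Z small}, such a $\xi$ exists for a proportion at most $18\epsilon+o(1)$ of the pairs $(f,d)$.

If $j<k$, then we are in case~(ii).
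The image of $\xi$ in $\Sel_2 J$ is nonzero, and it localizes into $\Xi_{p,j}$ for each $p \in T$.
By Lemma~\ref{L:useful} and Proposition~\ref{P:first}(b), such a Selmer element exists for some $j<k$ with probability at most $2k(15/16)^\nu+o(1) \le \epsilon+o(1)$.

So the proportion of exceptional pairs is at most $20\epsilon+o(1)$.
Now let $\epsilon \to 0$.
\end{proof}

\subsection{Density 1 for rational coefficients}

The \defi{Weil height} of $f \in \Q[x]$ of degree $n$ is the height of the point $(f_0:\cdots:f_n:1) \in \PP^{n+1}(\Q)$.

\begin{theorem}
\label{T:Weil}
Fix $g \ge 2$.
Order the separable polynomials $f \in \Q[x]$ of degree $2g+1$ by Weil height.
For a set of $f$ of density~$1$, the curve $y^2=f(x)$ has no rational point other than $\infty$, and no unexpected point of degree at most $g-2$.
\end{theorem}

\begin{proof}
Write $f=F/d$, with $d \ge 1$ prime to the content of $F \in \Z[x]$.
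The curve is $C_{F,d}$.
The height of $f$ is at most $X$ if and only if $F \in \calG_X$ and $d \le X$.
These pairs form a positive proportion of all the pairs in Theorem~\ref{T:main} with $D=X$.
\end{proof}

For monic $f \in \Q[x]$ of degree $n$, let $d$ be the least positive integer such that $d^if_i \in \Z$ for all $i$, and put
\[
 \Ht(f)=d \cdot \max\bigl\{1,|f_1|,|f_2|^{1/2},\ldots,|f_n|^{1/n}\bigr\}.
\]
For separable $f \in \Z[x]$, this is the height used in \cite{PS}.

\begin{theorem}
\label{T:monic}
Fix $g \ge 3$.
Order the monic separable polynomials $f \in \Q[x]$ of degree $2g+1$ by $\Ht$.
For a set of $f$ of density~$1$, the curve $y^2=f(x)$ has no unexpected point of degree at most $g-2$.
In particular, its only rational point is $\infty$.
\end{theorem}

\begin{proof}
Put $F(x)=d^nf(x/d)$.
Since $n$ is odd, the curve is isomorphic to $C_{F,d}$.
We have $\Ht(f) \le X$ if and only if $F \in \calF_X$ and $d \le X$.
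The map $f \mapsto (F,d)$ is injective.
Its image contains every pair with $d \ge 1$ prime to the coefficient of $x^{n-1}$ in $F$.
So the image again makes up a positive proportion of the pairs in Theorem~\ref{T:main} with $D=X$.
\end{proof}

\subsection{Effectivity}

\begin{theorem}
\label{T:effective}
There is a procedure that takes an odd degree hyperelliptic curve $C$ over $\Q$ as input and, if it halts, has proved that $C(\Q)=\{\infty\}$.
It halts for a density~$1$ set of curves in each of the families of Theorems~\ref{T:main}, \ref{T:Weil} and~\ref{T:monic}.
\end{theorem}

\begin{proof}
The procedure first checks that $J(\Q)$ is torsion-free; if this fails, it does not halt.
It then searches for integers $k \ge 0$ and $m'>m \ge 1$, and a finite set $T$ of odd primes, such that the following hold, with $\Xi_{p,j}$ defined as above for any $g$.
\begin{enumerate}[\upshape (1)]
\item For each $j<k$, no nonzero element of $\Sel_2 J$ localizes into $\Xi_{p,j}$ at every $p \in T$.
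\item If an element of $\Sel_{2^{m'}} J$ has nonzero image in $\Sel_2 J$, then its logarithm modulo $2^{m+1}$ is nonzero and lies on no line in $Z_{1,k,m}(f,d)$.
\end{enumerate}
The proof of Theorem~\ref{T:main} shows that (1) and (2) imply $C(\Q)=\{\infty\}$.

For each $\epsilon>0$, that proof also gives $k$, $m$ and $T$ for which (1) holds, and (2) holds with $\calS(J)$ in place of $\Sel_{2^{m'}} J$, outside a proportion $20\epsilon+o(1)$ of the pairs.
Since Selmer groups are finite, $\calS(J)$ and $\Sel_{2^{m'}} J$ have the same image in $\Sel_{2^{m+1}} J$ for large $m'$.
So the search succeeds on a set of density~$1$.

Finally, each condition can be checked.
Torsion subgroups, Selmer groups and their localization maps are computable.
For odd $p$, the map $C(\Q_p) \to \Jhat(\Q_p)$ can be read off from the special fiber of a regular model.
The set $Z_{1,k,m}(f,d)$ is computed as in the proof of \cite[Theorem~10.12]{PS}, which treats directions modulo~$2$.
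One first finds the finitely many torsion points on $C(\Q_2)$.
At each of them $\log$ has a simple zero, so its power series gives a neighborhood on which $\log \in 2^k\Z_2^g$ and the direction is constant modulo $2^{m+1}$.
On the compact complement of these neighborhoods, $\log$ is bounded away from~$0$, so finite precision suffices.
\end{proof}

\end{document}
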